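# Subexponential abc over number fields and a square-root bound towards Szpiro's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that over every number field the logarithmic height of an $abc$ triple of radical $R$ is $O_\varepsilon(R^\varepsilon)$. We also prove that every elliptic curve of conductor norm $N$ over a fixed number field has height $O_\varepsilon(N^{1/2+\varepsilon})$. The best previous bound for all elliptic curves over $\mathbf Q$ was $O(N\log\log N)$. Both results are unconditional and effective. Their proofs use neither linear forms in logarithms nor modularity. They rest on the semistability of a vector bundle on the Fermat curve and on two pigeonhole arguments.

## 1. Introduction

Bosser and Surroca [BS] asked which bounds for $S$-integral points, and which $abc$ inequalities over number fields, can be obtained from elliptic curves. Let $h$ be the absolute logarithmic height, and let $R$ be the radical of a triple $a+b=c$ in a fixed number field. Assuming the Hasse–Weil and Birch–Swinnerton-Dyer conjectures, they proved $h(a:b:c)\le\exp(O((\log 2R)^3))$.

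### Previous results

**The $abc$ conjecture** predicts $h(a:b:c)\ll\log 2R$. Over $\mathbf Q$, Stewart and Yu [SY] proved $h\ll R^{1/3}(\log R)^3$. Over number fields, Győry [G1] obtained the exponent $1+\varepsilon$. Győry [G2] and Scoones [Sc] later obtained $1/3+\varepsilon$ for suitable versions of the radical.

For coprime positive integers with $a\le c^{1-\eta}$, Pasten [P2] proved $\log c\le\exp(O_\eta(\sqrt{\log R\log\log R}))$. According to the recent preprint [A], which concerns integer triples, Zhang has proposed a proof of a subexponential bound. I have not been able to consult these two works in full. I therefore claim no priority for subexponential $abc$ over $\mathbf Q$, and I use nothing from them.

**Szpiro's conjecture**, in Frey's stronger form, predicts $h(E)\ll\log N$. Here $h(E)$ is the Faltings height and $N$ is the conductor. For all elliptic curves over $\mathbf Q$, Murty and Pasten [MP] proved $h(E)\ll N\log N$, and Pasten [P4] recently improved this to
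$$h(E)\ll N\log\log N.$$
Power savings were known for special families: the exponent $1/3+\varepsilon$ for Frey curves [SY], and $1/2+\varepsilon$ for curves with integral $j$-invariant [P3]. Over general number fields, von Känel [vK] bounded the logarithm of the discriminant by a large fixed power of $N$.

### New results

For $y\ge1$ put
$$\Psi(y)=\exp\Big(\frac{Q\log\log Q}{\log Q}\Big),\qquad Q=\max(100,\log y).$$
Then $\Psi(y)\ll_\varepsilon y^\varepsilon$ for every $\varepsilon>0$.

For a number field $K$, let $D_K$ be its absolute discriminant and let $\kappa_K$ be the product of its class number and regulator. In degree at most $d$, Landau's bound gives
$$1\ll_d\kappa_K\ll_d D_K^{1/2}(\log 3D_K)^{d-1}.\tag{1}$$

**Theorem 1.** *Let $K$ be a number field of degree at most $d$, and let $x\in K\setminus\{0,1\}$. Let $R$ be the product of the rational primes that lie below a prime of $K$ at which $x$ or $1-x$ is not a unit. Then*
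$$h(x)\le\kappa_K\,\Psi(R)^{C},$$
*where $C$ is effective and depends only on $d$.*

Take $x=a/c$. In the logarithmic notation of [BS] we have $\log R\le\operatorname{rad}_K(a:b:c)$, so
$$h(a:b:c)\ll_{d,\varepsilon}D_K^{1/2+\varepsilon}\exp\big(\varepsilon\operatorname{rad}_K(a:b:c)\big).$$

**Theorem 2.** *Let $K_0$ be a number field. Let $E/K_0$ be any elliptic curve, and let $N$ and $\Delta$ be the norms of its conductor and minimal discriminant. Then*
$$\max\{h(E),\ h(j_E),\ \log\Delta\}\le N^{1/2}\,\Psi(N)^{C}\ll_{K_0,\varepsilon}N^{1/2+\varepsilon},$$
*where $C$ is effective and depends only on $K_0$.*

Over $\mathbf Q$, a theorem of Pasten coming from Shimura curves improves the rate in Theorem 1. This removes the hypothesis $a\le c^{1-\eta}$ from the bound of [P2].

**Theorem 3.** *There is an absolute constant $C$ with the following property. For coprime positive integers $a+b=c$, and $Q=\max(100,\log\operatorname{rad}(abc))$,*
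$$\log c\le\exp\big(C\sqrt{Q\log Q}\big).$$

We also obtain a bound for the integral points studied in [BS].

**Corollary 4.** *Fix an elliptic curve $E:y^2=x^3+Ax+B$ with $A,B\in O_{K_0}$. Let $K\supseteq K_0$ have degree at most $d$ over $\mathbf Q$. Let $S$ be a finite set of primes of $K$, and put $\Sigma_S=\sum_{\mathfrak p\in S}\log N\mathfrak p$. Every $S$-integral point $P\ne O$ of $E(K)$ satisfies the effective bound*
$$h(x(P))\ll_{E,d,\varepsilon}D_K^{12+\varepsilon}\exp(\varepsilon\Sigma_S).$$

For bounded degree, the conditional bound of [BS] has a multiple of $(\log^+D_K)^2$ in place of $\varepsilon$ as the coefficient of $\Sigma_S$. The unconditional bounds from Baker's method, such as [Bi], contain a fixed power of the largest prime below $S$.

### Method

Baker's method loses a factor $p$ at a prime $p$, because it passes to elements congruent to $1$ modulo $p$. We replace this multiplicative congruence by an additive one.

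Suppose $h(x)$ is large. A first pigeonhole argument gives many field elements $z_a$ whose absolute values are close to those of $x^{a/n}$. A second gives a short sum $\sum\pm z_a$ that is small at every place where $1-x$ is small. Only about $R^{O(1/k)}$ elements are needed to find such a sum with at most $2k$ terms. The following proposition shows that no such sum can exist.

For a place $v$ of a number field $L$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value. Put $d_v=[L_v:\mathbf Q_v]$ and $\mu_v=d_v/[L:\mathbf Q]$. Let $\Sigma(x)$ consist of the finite places with $|1-x|_v<1$ and the infinite places with $|1-x|_v<1/2$.

**Proposition 5.** *Let $r\ge2$ and $n\ge r^3$ be integers, and let $a_1,\dots,a_r$ be distinct integers in $[0,n)$. Let $x\in L\setminus\{0,1\}$ and $z\in L^r\setminus\{0\}$. Let $b_v\ge0$ be real numbers, almost all zero. Suppose that*
$$|z_i|_v\le e^{b_v}|x|_v^{a_i/n}\quad\text{for all } i \text{ and } v,$$
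$$|z_1+\dots+z_r|_v\le|1-x|_v^{1/n}\quad\text{for all } v\in\Sigma(x).$$
*Then, for an effective absolute constant $c_0$,*
$$\frac{h(x)}n\le4r\sum_v\mu_vb_v+c_0r^2\log r.$$

The use of approximate $n$-th roots comes from the equivariant Thue–Siegel method of Bombieri [Bo] and Bombieri–Cohen [BC]. The case $r=2$ is closely related to their work. The use of semistability in Diophantine approximation goes back to Faltings and Wüstholz [FW].

Sections 2 and 3 prove Proposition 5. Section 4 contains the pigeonhole arguments, and Section 5 deduces the results above.

## 2. Auxiliary polynomials

In Sections 2 and 3, all implied constants are absolute and effective. Fix $r$, $n$ and $\mathbf a=(a_1,\dots,a_r)$ as in Proposition 5. Put
$$I=4nr^2,\qquad J=4r^2-4r+3,\qquad F=Z_1+\dots+Z_r.$$
Write $\mathbf C[Z]_m$ for the forms of degree $m$ in $Z=(Z_1,\dots,Z_r)$. This space has dimension $\rho(m)=\binom{m+r-1}{r-1}$. Put $\rho=\rho(I)$.

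Expand $P\in\mathbf C[Z,X^{\pm1}]$ as a power series in $F,Z_2,\dots,Z_r,X-1$. Its *weight* $\operatorname{wt}P$ is the least value of $k_1+nl$ among the terms
$$F^{k_1}Z_2^{k_2}\cdots Z_r^{k_r}(X-1)^l$$
that occur. Weight is additive on products.

Let $V$ be the $\mathbf Q$-vector space of all $P\in\mathbf Q[Z,X^{\pm1}]$ that are homogeneous of degree $I$ in $Z$, have $\operatorname{wt}P\ge I$, and involve only monomials $Z^{\mathbf i}X^j$ with
$$0\le j+\frac{\mathbf a\cdot\mathbf i}{n}\le J.\tag{2}$$
For each $\mathbf i$, condition (2) allows at most $J+1\le I$ values of $j$. All of them satisfy $|j|\le I$.

**Lemma 6.** *For every $x\in\mathbf C\setminus\{0,1\}$, the forms $P(Z,x)$ with $P\in V$ span $\mathbf C[Z]_I$.*

*Proof.* We use three standard facts about vector bundles on smooth complex projective curves. The slope of a bundle is its degree divided by its rank.

- A bundle that is not semistable has a unique maximal destabilizing subbundle.
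- Duals, line bundle twists and symmetric powers of semistable bundles are semistable [La, §6.4].
- Every bundle on $\mathbf P^1$ is a direct sum of line bundles.

*Step 1: a semistable bundle.* Let $Y$ be the projective Fermat curve $u^n+w^n=1$. The function $X=u^n$ defines a Galois cover $\pi:Y\to\mathbf P^1$ of degree $n^2$.

Let $D_0$, $D_1$ and $D_\infty$ be the divisors of zeros of $u$, zeros of $w$, and poles of $u$. Each is reduced of degree $n$, and $\pi^*[t]=nD_t$ for $t=0,1,\infty$. Inside $\mathbf C(Y)^r$ define
$$\mathcal E_0=\bigoplus_{i=1}^ru^{a_i}\mathcal O_Y,\qquad
\mathcal E=\ker\Big(\mathcal E_0\to\mathcal O_{D_1},\ y\mapsto\sum_i y_i\Big).$$
The bundle $\mathcal E_0$ is trivial, so $\mathcal E$ has degree $-n$.

We claim that $\mathcal E$ is semistable. If not, let $\mathcal G$ be its maximal destabilizing subbundle, of rank $s<r$. The Galois group of $\pi$, acting coordinatewise, preserves $\mathcal E$ and therefore preserves $\mathcal G$. So the reduced echelon basis of the generic fibre of $\mathcal G$ has entries in $\mathbf C(X)$. There are two cases.

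Suppose that the generic fibre is a coordinate subspace. Then $\mathcal G$ is the kernel of a surjection from a trivial bundle onto $\mathcal O_{D_1}$, so $\deg\mathcal G=-n$.

Otherwise, some echelon row with pivot $i$ has a nonzero entry $g(X)$ in a non-pivot column $j$. In the trivialization of $\mathcal E_0$, the Plücker coordinates of $\mathcal G$ are global sections of $(\det\mathcal G)^{-1}$. Two of them have ratio $\pm g(X)u^{a_i-a_j}$. At each of the $n$ points of $D_0$, this function has the same order
$$n\operatorname{ord}_0g+a_i-a_j\ne0.$$
Its degree is therefore at least $n$. Hence $\deg\mathcal G\le-n$.

In both cases $\mathcal G$ has slope at most $-n/s<-n/r$. This is a contradiction, and the claim follows.

*Step 2: symmetric powers.* The bundle
$$\mathcal F=\operatorname{Sym}^I(\mathcal E^\vee)\otimes\mathcal O_Y(nJD_\infty-ID_1)$$
is semistable, of slope $In/r+n^2J-nI=3n^2$.

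Identify its generic fibre with $\mathbf C(Y)[Z]_I$. Away from $D_1$, the bundle $\mathcal E^\vee$ has local basis $u^{-a_i}Z_i$. Along $D_1$ it has local basis $F/w,Z_2,\dots,Z_r$. This gives the local bases of $\mathcal F$ in the middle column below, where $Z'^{\mathbf k}=Z_2^{k_2}\cdots Z_r^{k_r}$ and $|\mathbf i|=|\mathbf k|=I$. The last column defines a bundle $\mathcal V$ on $\mathbf P^1$.

| Value of $X$ | Basis of $\mathcal F$ | Basis of $\mathcal V$ |
|---|---|---|
| $0$ | $u^{-\mathbf a\cdot\mathbf i}Z^{\mathbf i}$ | $X^{\lceil-\mathbf a\cdot\mathbf i/n\rceil}Z^{\mathbf i}$ |
| $\infty$ | $u^{nJ-\mathbf a\cdot\mathbf i}Z^{\mathbf i}$ | $X^{\lfloor J-\mathbf a\cdot\mathbf i/n\rfloor}Z^{\mathbf i}$ |
| $1$ | $w^{I-k_1}F^{k_1}Z'^{\mathbf k}$ | $(X-1)^{\lceil(I-k_1)/n\rceil}F^{k_1}Z'^{\mathbf k}$ |
| other | $Z^{\mathbf i}$ | $Z^{\mathbf i}$ |

By construction $H^0(\mathbf P^1,\mathcal V)=V\otimes\mathbf C$. Rounding changes each exponent by less than one, so
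$$\mathcal F\subseteq\pi^*\big(\mathcal V([0]+[1]+[\infty])\big),$$
with equality at the generic point.

If $\mathcal O(e)$ is a direct summand of $\mathcal V$, projection therefore gives a nonzero map $\mathcal F\to\pi^*\mathcal O(e+3)$. Semistability forces $3n^2\le n^2(e+3)$, that is, $e\ge0$. So $\mathcal V$ is generated by its global sections. Its fibre at $x$ is $\mathbf C[Z]_I$. ∎

Write $\|P\|_\infty$ and $\|P\|_1$ for the maximum and the sum of the absolute values of the coefficients of $P$.

**Lemma 7.** *The space $V$ has a basis $(P_\nu)$ with integer coefficients such that*
$$\sum_\nu\log\|P_\nu\|_\infty\ll\rho I\log r.$$

*Proof.* For a subspace $W\subseteq\mathbf Q^M$, let $H(W)\ge1$ be the Euclidean covolume of $W\cap\mathbf Z^M$. We use the standard relations [BG, §2.8]
$$H(W^\perp)=H(W),\qquad H(W_1\cap W_2)\le H(W_1)H(W_2).$$
By Bombieri–Vaaler [BV], $W$ has a basis of integer vectors whose sup norms have product at most $H(W)$. It therefore suffices to bound $H(V)$, with the monomials in (2) as coordinates.

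Let $\tau:\mathbf Q^M\to\mathbf Q^\rho$ be an integer matrix of operator norm at most $T$, where $T\ge1$. For every subspace $W\subseteq\mathbf Q^\rho$,
$$H(\tau^{-1}W)\le T^\rho H(W).\tag{3}$$
Indeed, $(\tau^{-1}W)^\perp=\tau^t(W^\perp)$. The kernel of $\tau^t$ on $W^\perp\cap\mathbf Z^\rho$ has covolume at least $1$, so the image has covolume at most $T^\rho H(W)$.

For $0\le l<4r^2$, let $\tau_l(P)\in\mathbf Q[Z]_I$ be the coefficient of $(X-1)^l$ in $P$. Since $|\binom jl|\le I^l$ for $|j|\le I$, the operator norm of $\tau_l$ is at most $I^{4r^2}$. The condition $\operatorname{wt}P\ge I$ says that
$$\tau_{4r^2-s}(P)\in W_s:=F^{ns}\,\mathbf Q[Z]_{I-ns}\qquad(1\le s\le4r^2).$$

Since $\|F^{ns}\|_1=r^{ns}$, Hadamard's inequality gives $\log H(W_s)\le ns\,\rho(I-ns)\log r$. Moreover,
$$\frac{\rho(I-ns)}{\rho}=\prod_{i=1}^{r-1}\Big(1-\frac{ns}{I+i}\Big)\le\exp\Big(-\frac{s}{16r}\Big).$$
With (3), this gives
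$$\log H(V)\le16r^4\rho\log I+\rho n\log r\sum_{s\ge1}se^{-s/(16r)}\ll\rho nr^2\log r.$$
In the last step we used $r^2\log I\le n^{2/3}\log(4n^2)\ll n$. ∎

## 3. Proof of Proposition 5

### A Wronskian

Put $m=I-4nr=4nr(r-1)$ and $\rho'=\rho(m)$. Then
$$\rho'\ge(m/I)^{r-1}\rho=(1-1/r)^{r-1}\rho\ge\rho/3.$$
Let $\partial^{[\mathbf k]}=\partial^{\mathbf k}/\mathbf k!$ denote the divided partial derivatives in $Z$. Embed $L$ in $\mathbf C$. The map
$$\mathbf C[Z]_I\to\mathbf C^{\rho'},\qquad G\mapsto\big(\partial^{[\mathbf k]}G(z)\big)_{|\mathbf k|=m}$$
is surjective. To see this, change coordinates linearly so that $z=(1,0,\dots,0)$, and apply the map to the forms $Z_1^{I-m}Z^{\mathbf k}$.

By Lemma 6, we can therefore choose $\rho'$ members $P_1,\dots,P_{\rho'}$ of the basis in Lemma 7 such that
$$\Omega(Z,X)=\det\big(\partial^{[\mathbf k]}P_\nu\big)_{|\mathbf k|=m,\ 1\le\nu\le\rho'}\in\mathbf Z[Z,X^{\pm1}]$$
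satisfies $\Omega(z,x)\ne0$. Put
$$D=4nr\rho',\qquad U=(J+1)\rho',\qquad\gamma=\frac1n\sum_{|\mathbf k|=m}\mathbf a\cdot\mathbf k.$$
These three numbers lie in $[0,\rho'I]$. The polynomial $\Omega$ has the following properties.

**(i)** It is homogeneous of degree $D$ in $Z$. By (2), each of its monomials $Z^{\mathbf i}X^j$ satisfies $|j|\le\rho'I$ and
$$0\le j+\frac{\mathbf a\cdot\mathbf i}n+\gamma\le J\rho'.$$

**(ii)** We have $\operatorname{wt}\Omega\ge nU$. Indeed, taking the derivatives in the coordinates $F,Z_2,\dots,Z_r$ only multiplies the determinant by a nonzero constant. In those coordinates, $\partial^{[\mathbf k]}$ lowers weight by at most $k_1$. By symmetry $\sum_{|\mathbf k|=m}k_1=\rho'm/r$. Hence
$$\operatorname{wt}\Omega\ge\rho'(I-m/r)=n\rho'(4r^2-4r+4)=nU.$$

**(iii)** We have $\log\|\Omega\|_1\ll\rho'I\log r$. Indeed, each $P_\nu$ has at most $(J+1)\rho\le(2r)^I$ terms, so
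$$\sum_{\mathbf k}\|\partial^{[\mathbf k]}P_\nu\|_1\le2^I\|P_\nu\|_1\le(4r)^I\|P_\nu\|_\infty.$$
Multiply over $\nu$, and use Lemma 7 and $\rho\le3\rho'$.

### Local estimates

We claim that at every place $v$,
$$|\Omega(z,x)|_v\le C_v\,e^{Db_v}\,|x|_v^{-\gamma}\max(1,|x|_v)^{J\rho'}\times
\begin{cases}|1-x|_v^U&\text{if }v\in\Sigma(x),\\ 1&\text{otherwise.}\end{cases}\tag{4}$$
Here $C_v=1$ at finite places, and $\log C_v\ll\rho'I\log r$ at infinite places.

For $v\notin\Sigma(x)$, this follows from (i), (iii) and the bound
$$|z^{\mathbf i}x^j|_v\le e^{Db_v}|x|_v^{j+\mathbf a\cdot\mathbf i/n}.$$

For $v\in\Sigma(x)$, write
$$\Omega=\sum_{|\mathbf k|=D}F^{k_1}Z_2^{k_2}\cdots Z_r^{k_r}\,\Omega_{\mathbf k}(X),\qquad\Omega_{\mathbf k}\in\mathbf Z[X^{\pm1}].$$
Then $\sum_{\mathbf k}\|\Omega_{\mathbf k}\|_1\le r^D\|\Omega\|_1$. By (ii), $\Omega_{\mathbf k}$ vanishes at $1$ to order at least
$$l_{\mathbf k}=\max(0,\lceil U-k_1/n\rceil)\le U.$$
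By hypothesis, $|F(z)|_v^{k_1}\le|1-x|_v^{k_1/n}$.

If $v$ is finite, then $|x|_v=1$, $|z_i|_v\le e^{b_v}$ and $|\Omega_{\mathbf k}(x)|_v\le|1-x|_v^{l_{\mathbf k}}$. This gives (4).

If $v$ is infinite, Schwarz's lemma on the disc $|X-1|\le1/2$ gives
$$|\Omega_{\mathbf k}(x)|_v\le2^{\rho'I}\|\Omega_{\mathbf k}\|_1\,(2|1-x|_v)^{l_{\mathbf k}}.$$
Also $|z_i|_v\le2e^{b_v}$ and $|x|_v^{-\gamma}\ge2^{-\rho'I}$. With (iii), this gives (4).

### The product formula

We have
$$-\sum_{v\in\Sigma(x)}\mu_v\log|1-x|_v\ge h(1-x)-\log2\ge h(x)-2\log2.$$
Take logarithms in (4) and sum with the weights $\mu_v$. The product formula, applied to $\Omega(z,x)$ and to $x$, gives
$$0\le D\sum_v\mu_vb_v+(J\rho'-U)h(x)+O(\rho'I\log r).$$
Since $U-J\rho'=\rho'$, dividing by $n\rho'$ proves Proposition 5. ∎

## 4. Two pigeonhole arguments

All the results of the introduction follow from the next statement.

**Theorem 8.** *Let $L$ be a number field of degree at most $d$. Let $\sigma,\sigma':K\to L$ be field embeddings, and let $\varphi:K^\times\to L^\times$ be either $\sigma$ or $\sigma/\sigma'$. Suppose that $x\in L\setminus\{0,1\}$ can be written as*
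$$x=\xi\,\varphi(\delta),\qquad\delta\in K^\times,\quad\xi\in L^\times,\quad h(\xi)\le B,\quad B\ge1.$$
*Suppose that $\delta$ is a unit outside the primes above a set $\mathcal P$ of $\omega$ rational primes. Let $Q\ge100$ be an upper bound for $\sum\log p$, summed over the primes $p$ that belong to $\mathcal P$ or lie below a finite place of $\Sigma(x)$.*

*Then, for every integer $k$ with $1\le k\le\sqrt{Q/\log Q}$,*
$$h(x)\le B\,\kappa_K\exp\Big(C\big(\omega\log2k+Q/k\big)\Big),$$
*where $C$ is effective and depends only on $d$.*

*Proof.* Put
$$C_1=48d+4c_0+1,\qquad n=\Big\lfloor\frac{h(x)}{C_1Q}\Big\rfloor.$$
Since $Q/k\ge\sqrt Q$, the exponential in the conclusion absorbs constants and fixed powers of $Q$. By the lower bound in (1), we may therefore assume $n\ge8k^3$. Then
$$C_1Q\le h(x)/n\le2C_1Q.\tag{5}$$

*Step 1: approximate powers.* Let $S_0$ be the set of primes of $K$ above $\mathcal P$, so $|S_0|\le d\omega$. Fix an infinite place $v_0$ of $K$. For an $S_0$-unit $y$, put
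$$\ell(y)=\Big((\operatorname{ord}_{\mathfrak p}y)_{\mathfrak p\in S_0},\ (d_v\log|y|_v)_{v\mid\infty,\ v\ne v_0}\Big).$$
The image of $\ell$ is a full lattice $\Lambda$. Its covolume is the regulator of $K$ times the order of the subgroup of the class group generated by $S_0$. In particular, the covolume is at most $\kappa_K$.

Consider the box
$$\mathcal B=[0,1/(2k))^{S_0}\times[0,\theta)^{\{v\mid\infty,\ v\ne v_0\}}.$$
For a sufficiently small effective $\theta=\theta(d)\le1$, this box injects into the torus defined by $\Lambda$. Indeed, if $\ell(y)\in\mathcal B-\mathcal B$, then $y$ is a unit of height $O_d(\theta)$. By the theorems of Northcott and Kronecker, it is a root of unity.

Now consider the points $(a/n)\ell(\delta)$ for integers $0\le a<n/B$. By averaging over the torus, some translate of $\mathcal B$ contains them modulo $\Lambda$ for at least $(n/B)\operatorname{vol}(\mathcal B)/\kappa_K$ values of $a$. Subtract the least such value from all of them. This gives a set $\mathcal A$ of integers in $[0,n/B)$ with
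$$|\mathcal A|\ge\frac{\theta^d\,n}{B\,\kappa_K\,(2k)^{d\omega}},\tag{6}$$
and, for each $a\in\mathcal A$, an $S_0$-unit $y_a$ with
$$\ell(y_a)-(a/n)\ell(\delta)\in\mathcal B-\mathcal B.$$

Consider the error $\big|\log|y_a|_v-(a/n)\log|\delta|_v\big|$ at a place $v$ of $K$. It is at most $(\log p)/(2k)$ above $p\in\mathcal P$, and it is zero at the other finite places. At the infinite places other than $v_0$ it is at most $1$. By the product formula, it is at most $d(1+Q/(2k))$ at $v_0$.

Put $z_a=\varphi(y_a)$. Since $a/n\le1/B$, at every place $v$ of $L$ we have
$$|z_a|_v\le e^{b_v}|x|_v^{a/n},\tag{7}$$
where
$$b_v=\frac{\big|\log|\xi|_v\big|}{B}+
\begin{cases}(\log p)/k&\text{if }v\mid p\in\mathcal P,\\ 2d(1+Q/(2k))&\text{if }v\mid\infty,\\ 0&\text{otherwise.}\end{cases}$$
These numbers do not depend on $a$. Since $\sum_v\mu_v\big|\log|\xi|_v\big|=2h(\xi)$, they satisfy
$$\sum_v\mu_vb_v\le4d\Big(1+\frac Q{2k}\Big).\tag{8}$$

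*Step 2: a short additive relation.* To each $k$-element subset $\mathcal T\subseteq\mathcal A$, attach the sum $s_{\mathcal T}=\sum_{a\in\mathcal T}z_a$.

Let $v\in\Sigma(x)$. By (7), all these sums lie in the ball about $0$ in $L_v$ of radius $e^{b_v}$ if $v$ is finite, and of radius $2ke^{b_v}$ if $v$ is infinite. Partition that ball into $M_v$ sets of diameter at most $|1-x|_v^{1/n}$. Using cosets at finite places and a square grid at infinite places, we can arrange that
$$M_v\le\big(p\,e^{b_v}|1-x|_v^{-1/n}\big)^{d_v}\quad(v\mid p),\qquad
M_v\le\big(7k\,e^{b_v}|1-x|_v^{-1/n}\big)^2\quad(v\mid\infty).$$
By (5), (8) and the definition of $Q$, there is a constant $C_2=C_2(d)$ with
$$\sum_{v\in\Sigma(x)}\log M_v\le C_2Q.$$

Suppose that $|\mathcal A|>ke^{C_2Q/k}$. Then
$$\binom{|\mathcal A|}k\ge(|\mathcal A|/k)^k>e^{C_2Q}.$$
So there are distinct subsets $\mathcal T$ and $\mathcal T'$ with
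$$|s_{\mathcal T}-s_{\mathcal T'}|_v\le|1-x|_v^{1/n}\quad\text{for every }v\in\Sigma(x).$$
After cancelling common indices, this difference is a sum of $r$ terms $\pm z_a$ with distinct $a\in[0,n)$. Here $2\le r\le2k$, so $n\ge r^3$.

By (7), Proposition 5 applies to these signed terms. Using (8) and $k^2\log2k\le Q$, it gives
$$\frac{h(x)}n\le32dk\Big(1+\frac Q{2k}\Big)+4c_0k^2\log2k\le(48d+4c_0)Q.$$
This contradicts (5).

Hence $|\mathcal A|\le ke^{C_2Q/k}$. Combining this with (5) and (6), we get
$$h(x)\le2C_1Qn\ll_d B\,\kappa_K\,Qk\,(2k)^{d\omega}e^{C_2Q/k}.$$
The theorem follows. ∎

## 5. Proofs of the main results

We first record a special case of Theorem 8. Since $\sum_{p\in\mathcal P}\log p\le Q$, we have $\omega\ll Q/\log Q$. For $Q\ge100$ we have $(\log Q)^3\le Q$, so $k=\lfloor\log Q\rfloor$ is admissible. With this choice,
$$h(x)\le B\,\kappa_K\exp\Big(C(d)\,\frac{Q\log\log Q}{\log Q}\Big).\tag{9}$$

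### Proof of Theorem 1

Apply (9) with $L=K$, $\varphi=\mathrm{id}$, $\delta=x$, $\xi=1$, $B=1$ and $Q=\max(100,\log R)$. ∎

### Proof of Theorem 2

Constants in this proof depend only on $K_0$. Fix a finite set of primes of $K_0$ that contains those above $6$ and generates the class group. Let $S$ be its union with the primes of bad reduction of $E$.

The ring of $S$-integers is principal and contains $1/6$. So $E$ has a model $y^2=f(t)$, where $f$ is a monic cubic with $S$-integral coefficients and $S$-unit discriminant [Si1, VIII.8].

Let $e_1,e_2,e_3$ be the roots of $f$, and let $L=K_0(e_1,e_2,e_3)$. The differences $e_i-e_j$ are units outside $S$. Hence so are
$$x=\frac{e_2-e_1}{e_3-e_1}\qquad\text{and}\qquad1-x=\frac{e_3-e_2}{e_3-e_1}.$$
We may therefore take $Q=\log N+O(1)$ in (9). We choose the field $K$ as follows.

- If $f$ is reducible over $K_0$, take $K=L$, $\varphi=\mathrm{id}$, $\delta=x$ and $\xi=1$. Then $[K:K_0]\le2$.
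- If $f$ is irreducible, take $K=K_0(e_1)$ and $\delta=f'(e_1)$. Let $\sigma$ and $\sigma'$ be the $K_0$-embeddings sending $e_1$ to $e_2$ and $e_3$. Then $x=-\sigma(\delta)/\sigma'(\delta)$, so we take $\xi=-1$.

The second choice is the classical conjugate-ratio form of Siegel's identity, also used in [P3]. It lets us work with the cubic field instead of the sextic one. In both cases $B=1$, and (9) gives
$$h(x)\le\kappa_K\Psi(N)^{O(1)}.\tag{10}$$

Next we show that $D_K\ll N$. At primes above $6$, the exponent of the relative discriminant of $K/K_0$ is bounded. At all other primes the ramification is tame, and there are three cases.

- At a prime of good reduction, the exponent is $0$.
- At a prime of multiplicative reduction, inertia acts on $E[2]$ through a group of order at most $2$, by Tate's uniformization. So the exponent is at most $1$.
- At a prime of additive reduction, the exponent is at most $[K:K_0]-1\le2$.

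In each case the exponent is at most the conductor exponent of $E$. Thus $D_K\ll N$. By (1) and (10),
$$h(x)\le N^{1/2}\Psi(N)^{O(1)}.$$

Finally, $j_E=256(x^2-x+1)^3/(x^2(1-x)^2)$, so $h(j_E)\le6h(x)+O(1)$. At each bad prime $\mathfrak p$, Tate's algorithm shows that the exponent of the minimal discriminant is at most $\max(0,-\operatorname{ord}_{\mathfrak p}j_E)+O(1)$. Hence
$$\log\Delta\ll h(j_E)+\log N.$$
The standard comparison of heights [Si2] gives $h(E)\ll1+h(j_E)+\log\Delta$. This proves the theorem. ∎

The factor $N^{1/2}$ enters only through $\kappa_K$. For curves with a fixed $2$-division field, (10) gives $h(E)\ll_\varepsilon N^\varepsilon$.

### Proof of Theorem 3

Put $R=\operatorname{rad}(abc)$. Pasten [P1] proved that for coprime positive integers $a+b=c$,
$$\prod_{p\mid abc}\operatorname{ord}_p(abc)\ll_\varepsilon R^{8/3+\varepsilon}.\tag{11}$$
Following [P2], we split the primes according to the size of their exponents.

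Put $x=a/c$ and $B_0=\exp\sqrt{Q\log Q}$. Let $\mathcal P$ be the set of primes with $|\operatorname{ord}_px|>B_0$, and put
$$\delta=\prod_{p\in\mathcal P}p^{\operatorname{ord}_px},\qquad\xi=x/\delta.$$
Then $h(\xi)\le B_0Q$. By (11), the number $\omega=|\mathcal P|$ satisfies $B_0^\omega\ll R^3$, so $\omega\ll\sqrt{Q/\log Q}$.

Apply Theorem 8 with $K=L=\mathbf Q$, $B=B_0Q$ and $k=\lfloor\sqrt{Q/\log Q}\rfloor$. Each of $\log B$, $\omega\log2k$ and $Q/k$ is $O(\sqrt{Q\log Q})$. Since $h(x)=\log c$, the theorem follows. ∎

### Proof of Corollary 4

Choose a point $P'$ with $2P'=P$, and put $L=K(E[2],P')$. Then $[L:K]\le24$. The extension $L/K$ is unramified outside the primes dividing $2(4A^3+27B^2)$ [Si1, VIII.1]. Hence $D_L\ll_{E,d}D_K^{24}$.

Let $e_1,e_2,e_3$ be the abscissae of the points of order $2$. Let $v$ be a finite place of $L$ that lies neither above $S$ nor above a prime dividing $2(4A^3+27B^2)$. The point $P$ has nonzero reduction at $v$, so the reduction of $P'$ is not killed by $2$. Thus each $x(P')-e_i$ is a $v$-unit.

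It follows that
$$\lambda=\frac{x(P')-e_1}{e_2-e_1}\qquad\text{and}\qquad1-\lambda=\frac{e_2-x(P')}{e_2-e_1}$$
are $v$-units. Theorem 1 therefore applies to $\lambda\in L$ with $\log R\le\Sigma_S+O_E(1)$. Since $h(x(P))\le4h(\lambda)+O_E(1)$, the corollary follows from (1). ∎
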